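# Asymptotic stability of transonic flows in two- and three-dimensional de Laval nozzles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that smooth steady flows accelerating from subsonic to supersonic speed in slender plane or round de Laval nozzles are nonlinearly asymptotically stable for the full compressible Euler equations. The wall and the sonic surface are curved, and the contraction ratio is arbitrary. The perturbations need no symmetry and may carry vorticity and entropy. At the inlet we impose a dissipative impedance condition of any strength. Two obstacles are absent from the quasi-one-dimensional model: the acoustic energy is indefinite in a region that communicates with the subsonic flow, and transverse waves are trapped in the convergent part. We treat the first with energy currents switched on upstream of the throat, and the second by commuting with two differential operators that define the trapped set.

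*Keywords:* compressible Euler equations; de Laval nozzle; transonic flow; trapping; nonlinear stability.

*2020 Mathematics Subject Classification:* 35B35, 35Q31, 76H05.

## 1. Introduction

The purpose of this article is to show that the smooth transonic flow through a slender de Laval nozzle is a dynamically stable solution of the Euler equations in physical space. Such flows are traditionally described by the quasi-one-dimensional model [1], which treats the gas as uniform on each cross section. Ohnawa and Suzuki [11] recently proved their nonlinear stability within that model. The model omits two phenomena, however thin the nozzle is.

**(I) The sonic surface is curved.** The gas does not cross it orthogonally, so sound can return from part of the supersonic region to the subsonic region. The conserved acoustic energy is indefinite there and does not exclude growing modes.

**(II) Transverse waves are trapped.** A wave can bounce across the nozzle, or spin along its wall, without travelling towards either end. In space dimension $n+1$ this happens near the section where the Mach number equals the root $M_*\in(0,1)$ of
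$$M_*^{-1}-M_*=\sqrt{n(\gamma+1)/2}.\tag{1.1}$$
For air in a round nozzle $M_*\approx0.49$, so every nozzle with a substantial contraction traps sound.

**Mathematical formulation.** Let $n\in\{1,2\}$, $(x,y)\in\mathbb R\times\mathbb R^n$ and $\gamma>1$. The state $U=(\rho,u,S)$ obeys
$$\rho_t+\operatorname{div}(\rho u)=0,\quad u_t+u\cdot\nabla u+\rho^{-1}\nabla p=0,\quad S_t+u\cdot\nabla S=0,\quad p=e^S\rho^\gamma.\tag{1.2}$$
We write $c^2=\gamma p/\rho$, $q=|u|$, $M=q/c$ and $B=q^2/2+c^2/(\gamma-1)$.

**Assumption (S).** $\bar U=(\bar\rho,\nabla\bar\Phi,0)$ is a smooth stationary solution with $\bar\rho>0$, defined near a segment $[x_1,x_2]\times\{0\}$ with $x_1<0<x_2$. The potential $\bar\Phi$ depends only on $(x,|y|)$. On the segment, $\bar\Phi_x>0$ and $\bar\Phi_{xx}>0$. At the origin, $\bar M=1$ and $\bar\Phi=0$.

The nozzle is a stream tube of this flow. With $\xi_i=\bar\Phi(x_i,0)$, set
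$$\varrho^n=n\int_0^{|y|}\bar\rho\,\bar\Phi_x\,R^{n-1}dR,\qquad \Omega=\{\xi_1<\bar\Phi<\xi_2,\ \varrho<\varepsilon\}.\tag{1.3}$$
Proposition 2.1 shows that every analytic convergent-divergent profile with a nondegenerate throat occurs in this way, up to a relative error $O(\varepsilon^2)$.

On the wall $\{\varrho=\varepsilon\}$ we impose the slip condition. The exit $\{\bar\Phi=\xi_2\}$ is supersonic and carries no condition. On the inlet $\Sigma=\{\bar\Phi=\xi_1\}$, whose inner normal is $\bar u/\bar q$, we require
$$S=0,\qquad \operatorname{curl}u=0,\qquad \rho u\cdot\bar u/\bar q=\bar\rho\bar q\,\bigl(1-\sigma(B-\bar B)\bigr),\tag{1.4}$$
where $\sigma>0$ is a constant. Thus the supply delivers less gas when the total enthalpy at the inlet rises. The limiting case $\sigma=0$ is the fixed mass flux used in [11].

The inlet meets the wall at an edge, which limits smoothness. We call a solution *regular* if it is smooth in $t$ with values in $W^{1,4}(\Omega)$, is smooth in all variables on $\overline\Omega\setminus\overline\Sigma$, has positive density, and satisfies $S=0$, $\operatorname{curl}u=0$ near $\overline\Sigma$.

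**Theorem 1.1.** *Assume (S) and $\sigma>0$. There is $\varepsilon_0>0$ such that, for every $\varepsilon\le\varepsilon_0$, every $m\in\mathbb N$ and every compact interval $I\subset(\xi_1,\xi_2)$, there are $N_1,\delta,C$ with the following property.*

*Let $U^0$ be smooth, satisfy the compatibility conditions of all orders on the wall, and equal $\bar U$ where $\bar\Phi\notin I$. If $\|U^0-\bar U\|_{H^{N_1}}\le\delta$, then the problem has a unique global regular solution with $U(0)=U^0$, and*
$$\|U(t)-\bar U\|_{W^{1,4}(\Omega)}\le C(1+t)^{-m}\|U^0-\bar U\|_{H^{N_1}(\Omega)}.$$

In particular the convergence is uniform. The inlet Mach number may be any number in $(0,1)$. The dissipation at the inlet is essential to the linear estimate on which the proof rests.

**Theorem 1.2.** *Assume (S) and let $\varepsilon$ be small.*

*(i) If $\sigma>0$, the linearized potential flow problem has no growing or neutral modes apart from constant potentials, and it satisfies a polynomial resolvent estimate uniformly in $\varepsilon$.*

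*(ii) If $\sigma=0$, $n=2$ and $\bar M(x_1,0)<M_*$, every polynomial resolvent estimate fails.*

The precise statements are Theorem 3.1 and Proposition 3.6. We do not treat shocks or nozzles that are not slender, and the constants $\delta,C$ in Theorem 1.1 depend on $\varepsilon$.

**Literature review.** For the quasi-one-dimensional model, the stability of standing shocks is due to Liu [10] and Rauch, Xie and Xin [12]. The smooth sonic transition in a finite nozzle was settled in [11], which is the work closest to ours.

The multidimensional theory of smooth transonic nozzle flow is mostly stationary. Kuz'min [9] solved a steady perturbation problem for accelerating plane flows; see also his earlier stability study [8]. Wang and Xin [16] constructed such flows in plane nozzles with flat throats. Yuan and He [20] and Weng and Xin [17] proved structural stability in approximate models. Local existence for unsteady potential flow near a corner between two walls was proved by Fang, Xiang and Xiao [5]. We know of no earlier nonlinear asymptotic stability theorem for a smooth transonic flow in a multidimensional nozzle with curved walls.

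**Main ideas of the proof.** Vorticity and entropy leave the nozzle in finite time, and a quasilinear wave equation remains. As Unruh observed [15], its geometry resembles that of a black hole.

Following [11], we use the conserved energy upstream and switch on a second current before the sonic point. In several dimensions this current must start downstream of the trapped waves, and we make it vanish there to infinite order. Its positivity at the throat comes from the acceleration, as in [9], and corresponds to the red-shift effect of Dafermos and Rodnianski [3]. The result is that a high-frequency mode which does not decay is negligible both on the inlet and near the throat.

It remains to show that no wave can hide between these two places. Normally hyperbolic trapping away from boundaries is understood from [19, 7, 4], and we borrow from those papers the use of defining functions and of the uncertainty principle. Our trapped rays reflect at the wall and include glancing rays, so those results do not apply. We construct defining operators that are differential and tangent to the wall, uniformly up to glancing.

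The resulting decay estimate loses derivatives. We combine it with a lossless top-order estimate that does not see the trapping, a strategy due to Dafermos, Holzegel, Rodnianski and Taylor [2].

**Organization of the article.** Section 2 constructs stationary solutions and introduces coordinates. Section 3 treats the linearized problem, and Section 4 proves Theorem 1.1. Local solvability is proved in the Appendix.

**Notation.** $\|\cdot\|$ is the $L^2$ norm, $\langle s\rangle=1+|s|$, and $\partial\varphi=(\varphi_t,\nabla\varphi)$. The letters $C,c_0$ denote positive constants. They are independent of $\varepsilon$ in Section 3 and may depend on it afterwards.

## 2. Construction of stationary solutions

**Proposition 2.1.** *Let $A>0$ be analytic on $[x_1,x_2]$, with $xA'(x)>0$ for $x\ne0$ and $A''(0)>0$. There is a flow satisfying (S) for which the wall of $\Omega$ is $|y|=\mathrm{const}\cdot\varepsilon A(x)^{1/n}+O(\varepsilon^3)$.*

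*Proof.* Fix $\bar B>0$. By Bernoulli's law, $\rho q$ is a function $j(q)$. It vanishes at both ends of its domain, and its only critical point is a nondegenerate maximum at the sonic speed. By the Morse lemma, $j(q_0)A=A(0)\max j$ has an analytic solution $q_0(x)$ with $q_0'>0$.

With $R=|y|$, the stationary equation is
$$\Phi_{RR}+\frac{n-1}{R}\Phi_R=\frac{\Phi_R^2\Phi_{RR}+2\Phi_x\Phi_R\Phi_{xR}}{c^2}-\Bigl(1-\frac{\Phi_x^2}{c^2}\Bigr)\Phi_{xx}.\tag{2.1}$$
Prescribe $\Phi=\int_0^xq_0$ and $\Phi_R=0$ on $R=0$. For $n=1$ the Cauchy–Kovalevskaya theorem gives a solution even in $R$. For $n=2$ the recursion for the coefficient of $R^i$ divides by $i^2$ instead of $i(i-1)$, so the same majorant applies. The formula for the wall follows from (1.3). ∎

On the axis, (2.1) reads $n\bar\Phi_{RR}=(\bar M^2-1)\bar\Phi_{xx}$. Hence $\bar\Phi_{xRR}(0,0)>0$, and the sonic surface of every flow satisfying (S) is curved.

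From now on we use the smooth coordinates $\xi=\bar\Phi$, $\eta=\varrho y/|y|$, in which $\Omega=(\xi_1,\xi_2)\times\{|\eta|<\varepsilon\}$. The indices $0,1$ refer to $t,\xi$, and $i,j\ge2$ refer to $\eta$. We have $\bar\rho\bar q^2dx\,dy=d\xi\,d\eta$ and
$$|\nabla_{x,y}\varphi|^2=\bar q^2\bigl(|\varphi_\xi|^2+r(\varphi)\bigr),\qquad r(\varphi)=r^{ij}\varphi_i\overline{\varphi_j}=r_1|\nabla_\eta\varphi|^2+r_2|\partial_\theta\varphi|^2 .$$
For $n=1$, $r_1=\bar\rho^2$ and $r_2=0$. For $n=2$, $\theta$ is the polar angle, $r_1=\bar\rho^2|y|^2/\varrho^2$ and $r_2=(\bar q|y|)^{-2}-r_1/\varrho^2$. These are smooth functions of $(\xi,|\eta|^2)$, because $\varrho^n/|y|^n=\bar\rho\bar q$ on the axis.

For potential flow write $u=\nabla(\bar\Phi+\varphi)$, normalized by $\varphi_t=\bar B-B$. Bernoulli's law makes $\rho$ a function of $(\xi,\eta,\partial\varphi)$. Put
$$\mathcal F^0=\frac{1-\rho/\bar\rho}{\bar q^2},\qquad \mathcal F^1=1-\frac\rho{\bar\rho}(1+\varphi_\xi),\qquad \mathcal F^i=-\frac\rho{\bar\rho}r^{ij}\varphi_j .$$
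The problem becomes
$$\partial_\mu\mathcal F^\mu=0\ \text{ in }\Omega,\qquad \varphi_\varrho=0\ \text{ on the wall},\qquad \mathcal F^1+\sigma\varphi_t=0\ \text{ on }\Sigma.\tag{2.2}$$
The matrix $G^{\mu\nu}=\partial\mathcal F^\mu/\partial\varphi_\nu$ is symmetric, being the Hessian of $p/(\bar\rho\bar q^2)$ in $\partial\varphi$. Its value $g^{\mu\nu}$ at $\partial\varphi=0$ has the quadratic form
$$g(\varphi)=a|\varphi_t|^2+2b\operatorname{Re}\varphi_t\overline{\varphi_\xi}+k|\varphi_\xi|^2-r(\varphi),$$
$$a=(\bar c\bar q)^{-2},\qquad b=\bar c^{-2},\qquad k=\bar M^2-1,\qquad b^2-ak=a.\tag{2.3}$$
We denote values on the axis by $a_0,b_0,k_0$ and $r_0\delta^{ij}$. The coefficients and their $\xi$-derivatives differ from these values by $O(\varepsilon^2)$.

**Lemma 2.2.** *We have $k_0'>0$ and $r_0'<0$. The function*
$$V=-k_0r_0/a_0=(\bar c^2-\bar q^2)(\bar\rho\bar q)^{2/n}\big|_{\eta=0}$$
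*satisfies $V'>0$ where $\bar M<M_*$, and $V'<0$ where $M_*<\bar M\le1$. Where $\bar M=M_*$ it has a nondegenerate maximum.*

*Proof.* Along the axis $\bar q$ and $\bar M$ increase and $\bar\rho$ decreases, all with nonzero derivative. Moreover $r_0=\bar\rho^2$ for $n=1$ and $r_0=\bar\rho/\bar q$ for $n=2$. Finally,
$$\frac{d\log V}{d\log\bar q}=\frac2n(1-\bar M^2)-\frac{(\gamma+1)\bar M^2}{1-\bar M^2}$$
has negative derivative in $\bar M\in(0,1)$ and vanishes at $M_*$, while $V'(0)=-k_0'r_0/a_0<0$. ∎

We fix $\xi_a\in(\xi_1,0)$ with $\bar M>M_*$ on the axis for $\xi\ge\xi_a$. We set $f=e^{-1/(\xi-\xi_a)}$ for $\xi>\xi_a$, and $f=0$ otherwise.

## 3. Linearized problem

Let
$$L=\partial_\mu g^{\mu\nu}\partial_\nu,\qquad Y=b\partial_t+k\partial_\xi,\qquad \mathcal A\varphi=\bigl(L\varphi,\ (Y\varphi+\sigma\varphi_t)|_\Sigma\bigr).$$
Replacing $\partial_t$ by $s\in\mathbb C$ gives $L_s$ and $\mathcal A_s$, and then $\partial\varphi$ means $(s\varphi,\nabla\varphi)$. Let $\mathcal Y=L^2(\Omega)\times L^2(\Sigma)$, and let $H^2_w$ be the space of $H^2$ functions with $\varphi_\varrho=0$ on the wall.

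**Theorem 3.1.** *Let $\sigma>0$ and let $\varepsilon$ be small. For $\operatorname{Re}s\ge0$ and $\varphi\in H^2_w$,*
$$\|\partial\varphi\|\le C\langle s\rangle^4\|\mathcal A_s\varphi\|_{\mathcal Y}.\tag{3.1}$$

In the proof we write $\mathcal A_s\varphi=(F,H)$ and $\mathcal H=\|(F,H)\|_{\mathcal Y}$.

### 3.1 Energy currents

For a real vector field $X=X^0\partial_t+X^1\partial_\xi$ and a real function $\beta$, define
$$J^\mu[X,\beta]=\operatorname{Re}\bigl[(X\varphi+\beta\varphi)g^{\mu\nu}\overline{\varphi_\nu}\bigr]-\tfrac12X^\mu g(\varphi),$$
$$K[X,\beta]=\tfrac12\partial_\mu(X^\mu g^{\lambda\nu})\varphi_\lambda\overline{\varphi_\nu}-\operatorname{Re}\bigl[(\partial_\mu X^\lambda)\varphi_\lambda g^{\mu\nu}\overline{\varphi_\nu}\bigr]-\beta g(\varphi).$$
Then
$$\partial_\mu J^\mu+K=\operatorname{Re}\bigl[(X\varphi+\beta\varphi)\overline{L\varphi}+\varphi\,g^{\mu\nu}\beta_\mu\overline{\varphi_\nu}\bigr].\tag{3.2}$$
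There is no flux through the wall when $\varphi_\varrho=0$.

We call $X$ *timelike* if it is a positive multiple of $\partial_t+v\partial_\xi$ with $d:=1-a(v-\bar q^2)^2>0$. For $X=\partial_t+v\partial_\xi$ and $\beta=0$,
$$2J^0=a|X\varphi|^2+d|\varphi_\xi|^2+r(\varphi),\qquad 2vJ^1=k|X\varphi|^2+d|\varphi_t|^2+v^2r(\varphi).\tag{3.3}$$
Thus $J^0[X,0]$ is positive definite for timelike $X$, and so is $J^1[X,0]$ in the supersonic region.

**Lemma 3.2.** *There are $\xi_b\in(\xi_a,0)$, a constant $\Lambda>0$, and smooth $X_\flat,X_\sharp,\beta$, all independent of $t$ and $\varepsilon$, such that the following holds for small $\varepsilon$.*

*(a) Both fields are timelike and equal $\Lambda\partial_t$ on $\Sigma$. For $\xi\le\xi_a$, $X_\sharp=\Lambda\partial_t$ and $\beta=0$. Near the exit, $\beta=0$.*

*(b) $K[X_\flat,0]\ge c_0|\partial\varphi|^2-C\mathbf 1_{\{\xi\le\xi_b\}}|\nabla_\eta\varphi|^2$.*

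*(c) $K[X_\sharp,\beta]\ge c_0f|\partial\varphi|^2$ and $|\nabla\beta|\le C(\xi-\xi_a)^{-4}f$.*

*(d) For $\xi\ge\xi_b$, $X_\flat^1\ge c_0$ and $(k_0/r_0)'\ge c_0$.*

*Proof.* For a function $W(\xi)$ we have
$$K[WX,W\beta]=WK[X,\beta]-W'J^1[X,0].\tag{3.4}$$
From $b^2-ak=a$ one computes
$$k\,g(\varphi)=|Y\varphi|^2-a|\varphi_t|^2-kr(\varphi),\qquad 2J^1[Y,0]=|Y\varphi|^2+a|\varphi_t|^2+kr(\varphi),$$
$$2K[Y,0]=-a_\xi|\varphi_t|^2-(kr)_\xi(\varphi)+O(\varepsilon)|\partial\varphi|^2 .$$
The error comes from $\nabla_\eta b$ and $\nabla_\eta k$, and vanishes on the axis. Hence, for functions $\mathsf f\ge0$ and $\mathsf w$ of $\xi$,
$$\begin{aligned}2K[-\mathsf fY,-\tfrac12k\mathsf w]={}&(\mathsf f'+\mathsf w)|Y\varphi|^2+\bigl((\mathsf fa)_\xi-\mathsf wa\bigr)|\varphi_t|^2\\&+\bigl((\mathsf fkr)_\xi-\mathsf wkr\bigr)(\varphi)+O(\varepsilon\mathsf f)|\partial\varphi|^2.\end{aligned}\tag{3.5}$$
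We first work on the axis with $\xi\le0$, and put $\Pi=|Y\varphi|^2+|\varphi_t|^2+|\nabla_\eta\varphi|^2$.

For $X_\flat$, take $\mathsf f=(\xi-\xi_1)e^{\lambda\xi}$ with $\lambda$ large, and $\mathsf w=0$. Then $\mathsf f'>0$ and $(\mathsf fa_0)'>0$, while $(\mathsf fk_0r_0)'>0$ near $\xi=0$. So (3.5) is at least $c_0\Pi-C\chi_0|\nabla_\eta\varphi|^2$, where $\chi_0$ is a cutoff vanishing near $0$.

For $X_\sharp$, take $\mathsf f=e^{\lambda\xi}f$ and $\mathsf w=\mathsf f'+(a_0'/a_0-\delta)\mathsf f$. The three coefficients in (3.5), divided by $\mathsf f$, become
$$2\mathsf f'/\mathsf f+a_0'/a_0-\delta,\qquad \delta a_0,\qquad -a_0(V'+\delta V).$$
By Lemma 2.2 they are bounded below by a positive constant on $(\xi_a,0]$ if $\delta$ is small and $\lambda$ is large. So (3.5) is at least $c_0\mathsf f\,\Pi$. The terms containing $\mathsf f'$ cancel in the last two coefficients also off the axis. Thus the unbounded quotient $\mathsf f'/\mathsf f$ appears only with a good sign.

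The form $\Pi$ degenerates only at $\xi=0$, in the direction of $\varphi_\xi$. Let $\chi_1\ge0$ be a cutoff supported in $\xi>\xi_a$ and equal to $1$ near $0$. In the degenerate direction, $K[\chi_1\partial_\xi,0]=\frac12k_0'|\varphi_\xi|^2>0$. By compactness, adding a small positive multiple of $\chi_1\partial_\xi$ to each field replaces $\Pi$ by $|\partial\varphi|^2$ in both lower bounds.

Now $X^1\ge0$ on $[\xi_1,0]$ and $X^1>0$ at $0$. Adding $\Lambda\partial_t$ with $\Lambda$ large makes both fields timelike and does not change $K$. By continuity, these properties persist for $\xi\le3\delta'$ and $|\eta|\le\varepsilon$, with some $\delta'>0$.

On $[2\delta',3\delta']$ interpolate convexly to the pair $(\partial_t+\bar q^2\partial_\xi,0)$, and keep that pair up to the exit. Multiply by a nonincreasing $W>0$ with $W=1$ for $\xi\le\delta'$ and $W'=-\lambda'W$ for $\xi\ge2\delta'$. By (3.3) and (3.4), $K$ is positive definite for $\xi\ge\delta'$ when $\lambda'$ is large. Finally choose $\xi_b$ close to $0$. Then (d) follows from timelikeness and Lemma 2.2. ∎

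We fix a cutoff $0\le\chi(\xi)\le1$ equal to $1$ for $\xi\le\xi_b$ and to $0$ for $\xi\ge\xi_b/2$. We take $\varepsilon$ so small that $k\le-c_0$ for $\xi\le\xi_b/8$.

Apply (3.2) to $e^{st}\varphi$ with either pair and integrate over $\Omega$. The exit flux is nonnegative. On $\Sigma$ we have $-J^1=\Lambda(\sigma|s\varphi|^2-\operatorname{Re}s\varphi\overline H)$. Therefore
$$2\operatorname{Re}s\int J^0+c_0\|s\varphi\|^2_{L^2(\Sigma)}+\int K\le C\mathcal H^2+\mathcal H\|X\varphi+\beta\varphi\|+C\int|\nabla\beta||\varphi||\partial\varphi|.\tag{3.6}$$

### 3.2 Low frequencies

With $(X_\flat,0)$, (3.6) gives
$$\|\partial\varphi\|^2\le C\mathcal H^2+C\|\chi\nabla_\eta\varphi\|^2.\tag{3.7}$$
Let $\varphi^\perp$ be $\varphi$ minus its mean over each cross section, so that $\|\varphi^\perp\|\le C\varepsilon\|\nabla_\eta\varphi\|$. Testing $L_s\varphi=F$ with $\chi^2\varphi^\perp$ yields
$$\int\chi^2r(\varphi)-\operatorname{Re}\int\chi^2\,Y\varphi\,\overline{\varphi^\perp_\xi}-\operatorname{Re}\int_\Sigma Y\varphi\,\overline{\varphi^\perp}\le C\varepsilon\bigl(\mathcal H+\langle s\rangle\|\partial\varphi\|\bigr)\|\partial\varphi\|.$$
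In the second term write $Y\varphi=b_0s\varphi+k_0\varphi_\xi+O(\varepsilon^2)|\partial\varphi|$. The means drop out of the first two summands, and $-k_0>0$. So this term is at least $-C\varepsilon\langle s\rangle\|\partial\varphi\|^2$. Since $Y\varphi=H-\sigma s\varphi$ on $\Sigma$, the third term is at least $-C\mathcal H\|\partial\varphi\|$. Thus
$$\|\chi\nabla_\eta\varphi\|^2\le C\varepsilon\langle s\rangle\|\partial\varphi\|^2+C\mathcal H\|\partial\varphi\|.$$
Together with (3.7), this proves (3.1) for $|s|\le c_1/\varepsilon$, where $c_1>0$ is independent of $\varepsilon$.

### 3.3 Trapped waves

Let $0<h\le2\varepsilon/c_1$. In the subsonic region, $h^2L_{i/h}$ has the quadratic form
$$\int|k|\,\bigl|(-ih\partial_\xi-b/|k|)\varphi\bigr|^2+h^2r(\varphi)-\frac a{|k|}|\varphi|^2 .\tag{3.8}$$
In this subsection and the next, $x$ and $u$ denote a new variable and a new unknown. They are defined for $\xi_1\le\xi\le\xi_b/4$ by
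$$dx=(r_0/|k_0|)^{1/2}d\xi,\qquad \varphi=(r_0|k_0|)^{-1/4}\exp\Bigl(\frac ih\int\frac{b_0}{|k_0|}d\xi\Bigr)u .$$
Let $\mathcal J$ be the range of $x$. Let $(\kappa,l)$ be dual to $(x,\eta)$. For a symbol $e$ polynomial in $(\kappa,l)$, let $\hat e$ be the operator obtained from $\hat\kappa=-ih\partial_x$ and $\hat l=-ih\nabla_\eta$, with coefficients on the left. In $L^2(dx\,d\eta)$, (3.8) is the form of
$$P=\hat\kappa A_1\hat\kappa+A_2\hat\kappa+\hat\kappa A_2+\hat l\cdot A_3\hat l+A_4(\eta\wedge\hat l)^2-A_5+h^2A_6 .$$
The $A_j$ are real smooth functions of $(x,|\eta|^2)$, independent of $h$ and $\varepsilon$. On the axis, $A_1=A_3=1$, $A_2=0$ and $A_5=\mathsf n(x):=1/V$. For $n=1$ we read $\eta\wedge l=0$.

Extend the $A_j$ to $x\in\mathbb R$ with bounded derivatives, preserving these values on the axis. By Lemma 2.2 we can arrange that $\mathsf n>0$ has exactly one critical point, a nondegenerate minimum. We translate it to $x=0$, so that $\nu(x):=\mathsf n'(x)/x>0$.

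We regard $P$ as a self-adjoint operator on $\mathbb R\times\{|\eta|<\varepsilon\}$ with domain $H_w^2$, and put $\|u\|_j=\sum_{|\alpha|\le j}\|(h\nabla)^\alpha u\|$. Rescaling the cylinder to radius one turns $h$ into $h/\varepsilon\le C$. The usual elliptic and trace estimates then give
$$\|u\|_2\le C(\|Pu\|+\|u\|),\qquad h\|u\|^2_{L^2(\mathrm{wall})}\le C\|u\|_1^2.\tag{3.9}$$

**Proposition 3.3.** *If $\varepsilon$ is small and $u\in L^2$ is supported in $x\in\mathcal J$, then*
$$\|u\|\le Ch^{-2}\|Pu\|_{-2},\qquad \|Pu\|_{-2}:=\sup_{0\ne\psi\in H^2_w}|\langle u,P\psi\rangle|/\|\psi\|_2 .$$

We need two lemmas. On an angular Fourier mode, $\eta\wedge\hat l$ acts as a number $\mu$. Put $z=(x,\kappa)$, $v=|\eta|^2$, $w=\eta\cdot l$ and $\lambda=|l|^2$. The symbol of $P$ on this mode is
$$p=A_1\kappa^2+2A_2\kappa+A_3\lambda+A_4\mu^2-A_5=\kappa^2+\lambda-\mathsf n(x)+O(v+\mu^2).$$
Its Hamilton field $H_p$ acts by
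$$\dot z=(p_\kappa,-p_x),\quad \dot v=4wp_\lambda,\quad \dot w=2\lambda p_\lambda-2vp_v,\quad \dot\lambda=-4wp_v .\tag{3.10}$$
This flow conserves $p$ and $v\lambda-w^2$. When $v=\mu=0$ we have $\dot z=\mathsf Mz$, where
$$\mathsf M=\begin{pmatrix}0&2\\ \nu(x)&0\end{pmatrix}.$$

**Lemma 3.4.** *Let $|\mu|\le C\varepsilon$. There are $\mathbb R^2$-valued functions $z_\pm(v)$, with derivatives bounded uniformly in $\varepsilon$ and $\mu$, such that $z_\pm=O(\varepsilon^2)$ for $|v|\le C\varepsilon^2$ and $z_-(\varepsilon^2)=0$. Moreover*
$$Z=z-z_+(v)-wz_-(v),\qquad e=H_pZ-\mathsf MZ$$
*satisfy, for bounded $x$, $|\eta|\le\varepsilon$ and all $(\kappa,l)$,*
$$|e|\le C\varepsilon\bigl(|Z|+|p|+|\eta\wedge l-\mu|\bigr).\tag{3.11}$$

*Proof.* Extend the coefficients smoothly to $v<0$. For small $(z_0,\mu^2)$, the equations $p=0$, $v\lambda=\mu^2$ at $z=z_0$ determine $(v,\lambda)$ near $(0,\mathsf n(0))$. Start (3.10) from this point with $w=0$. Since $\dot w>0$, the orbit is a smooth curve $(\tilde z,\tilde v,\tilde\lambda)(w)$ for small $w$. On it, $p=0$ and $\tilde v\tilde\lambda=w^2+\mu^2$.

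The function $\tilde v(w)$ has a nondegenerate minimum at $w=0$. By the Morse lemma and Whitney's theorem on even functions [18], we can write
$$\tilde z(w)=z_+(\tilde v(w);z_0,\mu^2)+w\,z_-(\tilde v(w);z_0,\mu^2),$$
with $z_\pm$ smooth in all variables near the origin. At $\mu=0$,
$$z_+(0;z_0,0)=z_0,\qquad z_-(0;z_0,0)=\tilde z'(0)=\mathsf Mz_0/(2\tilde\lambda(0)).$$
Since $\mathsf M$ is invertible, the implicit function theorem solves $z_-(\varepsilon^2;z_0,\mu^2)=0$ with $z_0=O(\varepsilon^2)$. We fix this $z_0$. Then $Z$, and hence $e$, vanishes along the orbit.

Explicitly,
$$e=(H_pz-\mathsf Mz)+\mathsf M(z_++wz_-)-4wp_\lambda(z_+'+wz_-')-(2\lambda p_\lambda-2vp_v)z_- .$$
This is a quadratic polynomial in $(\kappa,l)$ with coefficients $O(\varepsilon)$. For large $(\kappa,l)$, (3.11) therefore follows from the ellipticity of $p$.

For bounded $(\kappa,l)$ we have $w=O(\varepsilon)$. Compare the given point with the point of the orbit that has the same $w$, where $\tilde v=O(\varepsilon^2)$. Let $\Delta$ be the bracket in (3.11). Since $v\lambda=w^2+(\eta\wedge l)^2$,
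$$\tilde\lambda(v-\tilde v)=v(\tilde\lambda-\lambda)+(\eta\wedge l)^2-\mu^2 .$$
Using also $p_\lambda\ge1/2$, we obtain
$$|v-\tilde v|\le C\varepsilon^2|\lambda-\tilde\lambda|+C\varepsilon\Delta,\qquad |z-\tilde z|\le\Delta+C|v-\tilde v|,$$
$$|\lambda-\tilde\lambda|\le C(\Delta+|z-\tilde z|+|v-\tilde v|).$$
Hence $|z-\tilde z|+|\lambda-\tilde\lambda|\le C\Delta$ and $|v-\tilde v|\le C\varepsilon\Delta$. Between the two points, the formula for $e$ gives $|e_z|+|e_\lambda|\le C\varepsilon$ and $|e_v|\le C$. This proves (3.11). ∎

**Lemma 3.5.** *On the cylinder of radius one, with parameter $\hbar\le C$ in place of $h$, let $e_0,e_1,\dots,e_J$ be polynomial symbols of degree at most two with coefficients bounded in $C^1$. Suppose that $|e_0|\le\sum_{j\ge1}|e_j|$, and that over the wall $e_1,\dots,e_J$ are even in the normal momentum. Then for $u\in H^2_w$,*
$$\|\hat e_0u\|\le C\sum_{j\ge1}\|\hat e_ju\|+C\hbar^{1/2}\|u\|_2 .$$
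*The hypotheses are needed only within distance one of the support of $u$.*

*Proof.* We may assume that $\hbar$ is small. Use a quadratic partition of unity at scale $\hbar^{1/2}$ whose members have zero normal derivative on the wall. On each piece freeze the coefficients. If the piece meets the wall, use polar coordinates and freeze at a point of the wall. The commutators and the freezing errors total $O(\hbar^{1/2})\|u\|_2$.

Interior pieces are handled by Plancherel's theorem. A piece meeting the wall has an even extension in $H^2$, to which Plancherel's theorem applies. For $j\ge1$ the frozen $\hat e_j$ commutes with the reflection, so its norm on the whole space is $\sqrt2$ times its norm on the half space. ∎

*Proof of Proposition 3.3.* We first show that
$$\|u\|\le Ch^{-2}\|Pu\|\tag{3.12}$$
for $u\in H^2_w$ supported in any fixed bounded $x$-interval. By orthogonality and density we may take $u$ smooth, with $(\eta\wedge\hat l)u=\mu u$. Since $\|h\nabla u\|\ge|\mu|\varepsilon^{-1}\|u\|$, we have $\langle Pu,u\rangle\ge\|u\|^2$ if $|\mu|/\varepsilon$ is large. So assume $|\mu|\le C\varepsilon$.

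*Step 1: commutation.* Put $(u_1,u_2)=\hat Zu$. These functions belong to the same angular mode, and
$$\frac ihP\hat Zu=\frac ih\hat ZPu+\mathsf M\hat Zu+\hat eu+O_{L^2}(h\|u\|_1).\tag{3.13}$$
Over the wall, $Z$, $p$ and $\eta\wedge l$ are even in the normal momentum, because $z_-(\varepsilon^2)=0$. After rescaling, $e/\varepsilon$ has coefficients bounded in $C^1$. Lemmas 3.4 and 3.5, with $\hbar=h/\varepsilon$, give
$$\|\hat eu\|\le C\varepsilon(\|\hat Zu\|+\|Pu\|)+C(\varepsilon h)^{1/2}\|u\|_2 .$$

Take the real part of the inner product of (3.13) with $(u_2,u_1)$. The term containing $\mathsf M$ gives
$$2\|u_2\|^2+\langle\nu u_1,u_1\rangle\ge c_0\|\hat Zu\|^2 .$$
Since $\hat Z$ is tangent to the wall, it can be integrated by parts. So the term containing $Pu$ is at most $Ch^{-1}\|Pu\|\|u\|_2$.

On the left, the interior terms cancel by the symmetry of $P$. What remains is
$$h\operatorname{Im}\int_{\mathrm{wall}}A_3\bigl(\partial_\varrho u_1\,\overline{u_2}+\partial_\varrho u_2\,\overline{u_1}\bigr).$$
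On the wall, $\partial_\varrho u_j=-2\varepsilon z_{+,j}'(\varepsilon^2)u$ is a real multiple of $u$, while $u_1=(x-z_{+,1})u$ and $u_2=(\hat\kappa-z_{+,2})u$. The only contribution to the imaginary part therefore comes from
$$\operatorname{Im}\int_{\mathrm{wall}} A_3u\,\overline{\hat\kappa u}=-\frac h2\int_{\mathrm{wall}}(\partial_xA_3)|u|^2 .$$
By (3.9), the left side is $O(\varepsilon h)\|u\|_1^2$. Since $h\le C\varepsilon$, we conclude that
$$\|\hat Zu\|^2\le C\varepsilon h\|u\|_2^2+Ch^{-1}\|Pu\|\|u\|_2.\tag{3.14}$$

*Step 2: uncertainty principle.* We have $\frac ih[\hat Z_2,\hat Z_1]u=u+O_{L^2}(\varepsilon\|u\|_1)$, and $\hat Z_j^*-\hat Z_j$ is multiplication by a function of size $O(\varepsilon h)$. Hence
$$h\|u\|^2\le\|\hat Zu\|^2+C\varepsilon h\|u\|_1^2 .$$
With (3.14) and (3.9), this gives $\|u\|_2^2\le C\varepsilon\|u\|_2^2+Ch^{-2}\|Pu\|\|u\|_2$, and (3.12) follows.

*Step 3: rough functions.* Let $u$ be as in the proposition. Choose $\lambda_0$ with $P+\lambda_0\ge1$, and put $u'=\lambda_0(P+\lambda_0)^{-1}u$ and $u''=u-u'$. Then $\langle u'',(P+\lambda_0)\psi\rangle=\langle u,P\psi\rangle$, so $\|u''\|\le C\|Pu\|_{-2}$ by (3.9).

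Also $Pu'=\lambda_0u''$, and $u'=-u''$ outside $\mathcal J$. Let $\tilde\chi(x)$ be a cutoff equal to $1$ near $\mathcal J$. The local $H^1$ estimate on the support of $\tilde\chi'$ gives $\|P(\tilde\chi u')\|\le C\|u''\|$. Applying (3.12) to $\tilde\chi u'$ completes the proof. ∎

### 3.4 Completion of the resolvent estimate

*Proof of Theorem 3.1.* It remains to treat $|s|\ge c_1/\varepsilon$, which is large. Put
$$\mathcal D^2=\operatorname{Re}s\,\|\partial\varphi\|^2+\|s\varphi\|_{L^2(\Sigma)}^2+\int f|\partial\varphi|^2 .$$
Use (3.6) with $(X_\sharp,\beta)$. Since $|\varphi|\le|\partial\varphi|/|s|$, we have $J^0\ge c_0|\partial\varphi|^2$. Since $f$ vanishes to infinite order at $\xi_a$, Young's inequality gives
$$(\xi-\xi_a)^{-4}f\,|\varphi||\partial\varphi|\le\bigl(\delta f+C_\delta|s|^{-6}\bigr)|\partial\varphi|^2$$
for every $\delta>0$. Hence
$$\mathcal D^2\le C\bigl(\mathcal H^2+\mathcal H\|\partial\varphi\|+|s|^{-6}\|\partial\varphi\|^2\bigr).\tag{3.15}$$
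This proves (3.1) if $\operatorname{Re}s\ge1$.

Otherwise, after complex conjugation if necessary, $h=1/\operatorname{Im}s$ satisfies $0<h\le2\varepsilon/c_1$. Since $f\ge c_0$ for $\xi\ge\xi_b$, we have $\|L_{i/h}(\chi\varphi)\|\le C(\mathcal H+\mathcal D)$. The inlet condition gives
$$\|\varphi\|_{L^2(\Sigma)}+\|h\varphi_\xi\|_{L^2(\Sigma)}\le Ch(\mathcal H+\mathcal D).$$
Let $u$ correspond to $\chi\varphi$, extended by zero beyond the inlet. Green's formula yields $\|Pu\|_{-2}\le Ch(\mathcal H+\mathcal D)$. By Proposition 3.3, $\|s\chi\varphi\|\le C|s|^2(\mathcal H+\mathcal D)$.

Testing the equation with $\chi^2\varphi$ gives the same bound for $\chi\nabla\varphi$, and $\mathcal D$ controls $\partial\varphi$ where $\chi\ne1$. Thus
$$\|\partial\varphi\|^2\le C|s|^4(\mathcal H^2+\mathcal D^2).$$
Substituting (3.15) and absorbing $C|s|^{-2}\|\partial\varphi\|^2$ proves (3.1). ∎

### 3.5 Fixed mass flux

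**Proposition 3.6.** *Let $n=2$, $\sigma=0$ and $\bar M(x_1,0)<M_*$. For each small $\varepsilon$ there are $c_\varepsilon>0$, real $\omega_j\to\infty$ and nonzero $\varphi_j\in H^2_w$ with $\|\mathcal A_{i\omega_j}\varphi_j\|_{\mathcal Y}\le e^{-c_\varepsilon\omega_j}\|\varphi_j\|$.*

*Proof.* Choose $\xi'>\xi_1$ with $V'>0$ on $[\xi_1,\xi']$. Consider (3.8) on this slab, on the mode $e^{ij\theta}$, with $h=\mu/j$ and a Dirichlet condition at $\xi'$. Its zeroth-order coefficient is
$$\frac{\mu^2-\Theta}{\bar q^2|y|^2},\qquad \Theta=\frac{|y|^2}{\bar c^2-\bar q^2}=\varrho^2\bigl(V^{-1}+O(\varepsilon^2)\bigr).$$
Let $\Theta_0=\max\Theta$. On the downstream half of the slab, $\Theta\le\Theta_0-2\delta$ for some $\delta>0$.

The lowest eigenvalue is nonnegative for $\mu^2=\Theta_0$. For $\mu^2=\Theta_0-\delta$ and large $j$ it is negative. To see this, test with a fixed narrow bump near a maximum point of $\Theta$, multiplied by $e^{ij\theta+ib\xi/(|k|h)}$ with $b/|k|$ frozen at that point.

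So the eigenvalue vanishes for some $\mu_j$ in between. Its eigenfunction solves $L_{i\omega_j}\varphi=0$, with $\omega_j=j/\mu_j$, and satisfies the natural conditions $Y\varphi=0$ on $\Sigma$ and $\varphi_\varrho=0$ on the wall.

The zeroth-order coefficient is uniformly positive on the downstream half. Test the equation with $e^{2d(\xi)/h}\varphi$, where $d$ vanishes on the upstream half and has a small positive slope on the other. This is Agmon's estimate, and it shows that $\varphi$ is exponentially small in $H^1$ near $\xi'$. Cutting off there gives $\varphi_j$. ∎

## 4. Nonlinear problem

We now fix a small $\varepsilon$ and prove Theorem 1.1. A solution of (2.2) is called regular if it is smooth in $t$ with values in $W^{2,4}(\Omega)$, and smooth in all variables away from $\overline\Sigma$.

Let $0\le\zeta(\xi)\le1$ vanish near $\xi_1$ and equal $1$ for $\xi\ge\xi_a$. Put $D^\alpha=\partial_t^{\alpha_1}(\zeta\partial_\xi)^{\alpha_2}$. These operators preserve the wall condition. Define
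$$[v]_\ell=\sum_{|\alpha|\le\ell}\|D^\alpha v\|+\sum_{|\alpha|\le\ell-1}\|D^\alpha v\|_{H^1}+\sum_{|\alpha|\le\ell-2}\|D^\alpha v\|_{W^{1,4}},$$
$$E_\ell(t)=[\partial\varphi(t)]_\ell,\qquad \mathcal N(T)=\sup_{0\le t\le T}\bigl(E_N(t)+\langle t\rangle^m\|\partial\varphi(t)\|\bigr).$$
The theorem follows from a local existence lemma, proved in the Appendix, and an a priori estimate.

**Lemma 4.1.** *(i) There are $\delta_*,\tau>0$ such that a regular solution of (2.2) on $[T-1,T]$ with $\sup E_6\le\delta_*$ extends uniquely to $[T-1,T+\tau]$. For the linearized problem with smooth sources, no smallness is needed.*

*(ii) Given $N,T_0$ and $I$, there are $N_1,\delta,C$ such that data as in Theorem 1.1 generate a unique regular solution of the Euler problem on $[0,T_0]$, with $[U-\bar U]_N\le C\|U^0-\bar U\|_{H^{N_1}}$.*

**Proposition 4.2.** *Let $m\ge4$ and let $N$ be large in terms of $m$. There are $\delta_1,C$, independent of $T\ge1$, such that every regular solution of (2.2) on $[0,T]$ with $\mathcal N(T)\le\delta_1$ satisfies*
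$$\mathcal N(T)\le C\mathcal N(1),\qquad E_6(t)\le C\langle t\rangle^{-3m/4}\mathcal N(1).$$

*Proof of Theorem 1.1.* While $U$ is close to $\bar U$, particles move with $d\xi/dt\ge\frac12\min\bar q^2$. So after a fixed time $T_1$, all the gas in $\Omega$ has entered through $\Sigma$. Transport of entropy and vorticity shows that the flow is then isentropic and irrotational, and hence solves (2.2).

Apply Lemma 4.1(ii) with $T_0=T_1+1$, and take $T_1$ as the new origin of time. Then $\mathcal N(1)\le C\|U^0-\bar U\|_{H^{N_1}}$. By Proposition 4.2 and continuity, $\mathcal N(T)\le C\mathcal N(1)<\min(\delta_1,\delta_*)$ as long as the solution exists. Lemma 4.1(i) makes it global. Finally $\|U-\bar U\|_{W^{1,4}}\le CE_6$, and $m$ is arbitrary. ∎

The rest of this section proves Proposition 4.2.

### 4.1 Basic estimates

Write $\mathcal F^\mu=g^{\mu\nu}\varphi_\nu+\mathcal Q^\mu$, and put
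$$R_\alpha^\mu=D^\alpha\mathcal Q^\mu-(G-g)^{\mu\nu}D^\alpha\varphi_\nu,\qquad \ell'=\lfloor\ell/2\rfloor+3 .$$
For $6\le\ell\le N$ and $1\le|\alpha|\le N$,
$$[\mathcal Q]_\ell\le CE_{\ell'}E_\ell,\qquad \|R_\alpha\|_{H^1}+\|\partial_tR_\alpha\|\le CE_{N'}E_N.\tag{4.1}$$
Indeed, each term contains at least two factors $D^{\alpha'}\partial\varphi$, and all but the highest are bounded in $W^{1,4}$ by $E_{\ell'}$, respectively $E_{N'}$. In $R_\alpha$ every factor has $|\alpha'|<N$. In dimension at most three, $W^{1,4}$ is an algebra that acts by multiplication on $L^2$ and $H^1$.

**Lemma 4.3.** *Let $\sup E_N$ be small and $6\le\ell\le N$.*

*(a) $E_\ell\le C\sum_{|\alpha|\le\ell}\|\partial D^\alpha\varphi\|$.*

*(b) If $\mathcal S\Subset\mathcal S'$ are relatively open slabs in $\{\xi_1\le\xi<\xi_b/4\}$, then*
$$\sum_{|\alpha|\le N}\|\partial D^\alpha\varphi\|_{L^2(\mathcal S)}\le C\sum_{i\le N}\|\partial\partial_t^i\varphi\|_{L^2(\mathcal S')}+CE_{N'}E_N .$$

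*(c) On each time interval of length one, $\sup E_\ell\le C(\sup\|\partial\varphi\|)^{1-\ell/N}(\sup E_N)^{\ell/N}$.*

*Proof.* (a) For large $C_1$, the operator $(C_1\zeta-k)\partial_\xi^2+r^{ij}\partial_i\partial_j$ is elliptic on $\overline\Omega$. Its Neumann problem satisfies the $W^{2,p}$ estimates for $p=2,4$. Indeed it has no mixed derivatives $\partial_\xi\partial_i$, so we may lift the data on the two ends and reflect evenly across them.

Apply this to $\psi=D^\alpha\varphi$. By the equation $L\varphi=-\partial_\mu\mathcal Q^\mu$, the right side consists of:

- first derivatives of $\psi$, $\psi_t$ and $\zeta\psi_\xi$;
- first and second derivatives of $D^{\alpha'}\varphi$ with $\alpha'_1=\alpha_1$ and $\alpha_2'<\alpha_2$;
- the term $D^\alpha\partial_\mu\mathcal Q^\mu$.

At the exit, $\psi_\xi=\zeta\psi_\xi$. Near the inlet, $\psi=0$ if $\alpha_2>0$; otherwise $k\psi_\xi=-(b+\sigma)\psi_t-D^\alpha\mathcal Q^1$ on $\Sigma$. Induct on $|\alpha|$, first with $p=2$, and then with $p=4$ using $H^1\subset L^4$. This gives (a) up to a term $C[\mathcal Q]_\ell$, which (4.1) allows us to absorb.

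(b) On these slabs we may take $C_1=0$, so $\zeta\psi_\xi$ does not appear on the right. The local $H^2$ estimate then gives (b) by induction on $\alpha_2$, shrinking the slab at each step.

(c) Let $e_j=\sup_t\sum_{|\alpha|\le j}\|D^\alpha\partial\varphi\|$. Landau's inequality applies to $\partial_t$ on a unit interval. It also applies to $-\zeta\partial_\xi$, which generates a semigroup on $L^2(\Omega)$. Hence $e_j^2\le Ce_{j-1}e_{j+1}$, and (c) follows from (a). ∎

### 4.2 Estimates on the higher order derivatives

**Lemma 4.4.** *If $T\ge1$ and $\sup E_N$ is small, then*
$$\sup_{[0,T]}E_N^2\le C\Bigl(E_N(0)^2+\sup_{[0,T]}\|\partial\varphi\|^2+\int_0^T\bigl(\|\partial\varphi\|^2+E_{N'}E_N^2\bigr)dt\Bigr).$$
*For the homogeneous linearized problem this holds without smallness and without the cubic term.*

*Proof.* Let $\mathcal M$ be the bracket plus $\sup E_{N'}^2E_N^2$. It suffices to prove $\sup E_N^2\le C\mathcal M$. We use (3.2) with $G$ in place of $g$. Only $G$ and $XG$ enter $K$, and below $X^1$ is supported where $\zeta=1$. So $K$ changes by $O(E_3)$ times the energy density.

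*Step 1: time derivatives.* The function $\psi=\partial_t^N\varphi$ satisfies, with $R=R_{(N,0)}$,
$$\partial_\mu(G^{\mu\nu}\psi_\nu)=-\partial_\mu R^\mu,\qquad G^{1\nu}\psi_\nu+\sigma\psi_t=-R^1\ \text{ on }\Sigma .$$
Its conormal derivative on the wall is a multiple of $\psi_\varrho=0$. Use $(X_\sharp,\beta)$. The inlet flux is at least $-C|R^1|^2$, the exit flux is nonnegative, and $J^0\ge c_0|\partial\psi|^2-C\psi^2$. By (4.1) and Lemma 3.2(c),
$$\sup\|\partial\psi\|^2+\iint f|\partial\psi|^2\le C\mathcal M+C\sup\|\psi\|^2+C\iint(\xi-\xi_a)^{-8}f\psi^2.\tag{4.2}$$
At each point of $\Omega$ and for $0<\vartheta\le1$, interpolation in time gives
$$\int_0^T\psi^2dt\le\vartheta\int_0^T\psi_t^2dt+C\vartheta^{1-N}\int_0^T\varphi_t^2dt .$$
Choose $\vartheta$ to be a small multiple of $(\xi-\xi_a)^8$. Since $(\xi-\xi_a)^{-8N}f$ is bounded, the last term of (4.2) is absorbed up to $C\mathcal M$. The term $\sup\|\psi\|^2$ is absorbed by Landau's inequality. Interpolating once more, we obtain
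$$\sum_{i\le N}\Bigl(\sup\|\partial\partial_t^i\varphi\|^2+\iint f|\partial\partial_t^i\varphi|^2\Bigr)\le C\mathcal M.\tag{4.3}$$

*Step 2: the subsonic region.* By (4.3) and Lemma 4.3(b), for $|\alpha|\le N$,
$$\sup\|\partial D^\alpha\varphi\|^2_{L^2(\xi<\xi_b/2)}+\int_0^T\|\partial D^\alpha\varphi\|^2_{L^2(\xi_b<\xi<\xi_b/2)}dt\le C\mathcal M.\tag{4.4}$$

*Step 3: the throat and the supersonic region.* In this step norms are taken over $\{\xi>\xi_b\}$. For $i+j\le N$ put $\psi=\partial_t^i\partial_\xi^j\varphi$ and $\psi'=\partial_t^i\partial_\xi^{j-1}\varphi$, with $\psi'=0$ if $j=0$. We prove by induction on $j$ that
$$\sup\|\partial\psi\|^2+\int_0^T\bigl(\|\partial\psi\|^2+\|\nabla_\eta^2\psi'\|^2\bigr)dt\le C\mathcal M.\tag{4.5}$$
The case $j=0$ follows from (4.3). Let $j\ge1$, and let $\mathrm{Err}$ denote any term with $\int\|\mathrm{Err}\|^2dt\le C\mathcal M$.

By (4.1) and the induction hypothesis, the equation for $\psi'$ reads
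$$r:\nabla^2_\eta\psi'=k\psi_\xi+\mathrm{Err},$$
where $r=(r^{ij})$. On a ball, $\|\nabla_\eta^2v\|\le\|\Delta_\eta v\|$ for functions satisfying the Neumann condition. Since $r=r_0\,\mathrm{Id}+O(\varepsilon^2)$, it follows that
$$\|\nabla_\eta^2\psi'\|\le C_2\|\psi_\xi\|+\|\mathrm{Err}\|,\tag{4.6}$$
with $C_2$ independent of $\varepsilon$ and $j$. The equation for $\psi$ is
$$\begin{aligned}\partial_\mu(G^{\mu\nu}\psi_\nu)&=-j(\partial_\xi g^{\mu\nu})\partial_\mu\partial_\nu\psi'+\mathrm{Err}\\&=-j\bigl(r_0(k/r_0)_\xi\,\psi_\xi+O(\varepsilon^2)\nabla_\eta^2\psi'\bigr)+\mathrm{Err}.\end{aligned}$$
Use the multiplier $(1-\chi)X_\flat$. By (4.4), all terms located where $\chi\ne0$ contribute at most $C\mathcal M$. Moreover $X_\flat\psi=X_\flat^1\psi_\xi+\mathrm{Err}$, because $\psi_t$ is a first derivative of $\partial_t^{i+1}\partial_\xi^{j-1}\varphi$.

By Lemma 3.2(d) and (4.6), the terms proportional to $j$ contribute at most $-j(c_0-C\varepsilon^2)\int\|\psi_\xi\|^2dt$, up to products with $\mathrm{Err}$. Here $c_0$ and $C$ are independent of $\varepsilon$ and $j$, so this is nonpositive for $\varepsilon\le\varepsilon_0$, with $\varepsilon_0$ independent of $N$. Products with $\mathrm{Err}$ are absorbed using Lemma 3.2(b). This proves (4.5).

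The lemma now follows from (4.4), (4.5) and Lemma 4.3(a). ∎

### 4.3 Decay with loss of derivatives

**Lemma 4.5.** *For every $m$ there is $\ell$ with the following property. If $T\ge1$ and $\psi\in C^\infty((-\infty,T];H^2_w)$ vanishes for $t\le0$, then*
$$\sup_{t\le T}\langle t\rangle^m\|\partial\psi\|\le C\sum_{i<\ell}\|\langle t\rangle^m\partial_t^i\mathcal A\psi\|_{L^2(0,T;\mathcal Y)} .$$

*Proof.* We first remove the constant mode. Let $\mathcal X$ be the completion of the pairs $(\lambda,v)\in\mathbb C\times H^2_w$ with $\int v=0$, in the norm $|\lambda|+\|\nabla v\|+\|\mathcal A_0v\|_{\mathcal Y}$. Set
$$\mathcal T(s)(\lambda,v)=\lambda\,(as+b_\xi,\ b+\sigma)+\mathcal A_sv .$$
This is a polynomial family of bounded operators $\mathcal X\to\mathcal Y$. For $s\ne0$ it equals $\mathcal A_s(\lambda/s+v)$. Theorem 3.1, and continuity at $s=0$, give
$$\|(\lambda,v)\|_{\mathcal X}\le C\langle s\rangle^6\|\mathcal T(s)(\lambda,v)\|_{\mathcal Y}\qquad(\operatorname{Re}s\ge0).\tag{4.7}$$

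Next, $\mathcal T(s)$ has dense range for large real $s$. Take smooth $(F_0,H_0)$ and a nonzero $0\le\vartheta\in C_c^\infty(0,1)$. By Lemma 4.1(i), $\mathcal A\psi=\vartheta(t)(F_0,H_0)$ has a global regular solution vanishing in the past. Identity (3.2) with $X_\flat$ bounds its energy by $Ce^{C_0t}$, with $C_0$ independent of the data. The linear case of Lemma 4.4 gives the same bound for $E_N$. So for large $s$ its Laplace transform lies in $H^2_w$, and $\mathcal A_s$ maps it to a nonzero multiple of $(F_0,H_0)$.

By (4.7) and the method of continuity, $\mathcal T(s)$ is invertible for all $\operatorname{Re}s\ge0$. Define $\mathcal R(s)(F,H)=(\lambda+sv,\nabla v)$, where $(\lambda,v)=\mathcal T(s)^{-1}(F,H)$. Then $\mathcal R$ is holomorphic near the closed half plane, and it and each of its derivatives grow at most polynomially there. By the Paley–Wiener theorem, the Fourier multiplier $\mathcal R(\partial_t)$ is causal.

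For functions compactly supported in time, $\mathcal R(\partial_t)\mathcal A\psi=\partial\psi$. Extend the given $\psi$ to such a function. By causality, $\partial\psi$ agrees for $t\le T$ with $\mathcal R(\partial_t)$ applied to any compactly supported extension of $\mathcal A\psi|_{t\le T}$. Choose an extension by reflection, supported in $t\le T+1$. Plancherel's theorem and Sobolev's inequality in $t$ give the claim. ∎

### 4.4 Completion of the a priori estimate

*Proof of Proposition 4.2.* Take $\ell\ge6$ from Lemma 4.5 and $N\ge4\ell$, so that $N'\le2N/3$. Write $\mathcal N=\mathcal N(T)$. By Lemma 4.3(c),
$$E_\ell(t)\le C\mathcal N\langle t\rangle^{-3m/4},\qquad E_{N'}(t)\le C\mathcal N\langle t\rangle^{-m/3}.\tag{4.8}$$
Subtract a constant so that $\varphi(0)$ has mean zero. Apply Lemma 4.5 to $\vartheta(t)\varphi$, where $\vartheta=0$ for $t\le0$ and $\vartheta=1$ for $t\ge1$. The commutator with $\vartheta$ contributes $C\mathcal N(1)$.

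Since $\mathcal A\varphi=-(\partial_\mu\mathcal Q^\mu,\mathcal Q^1|_\Sigma)$, the remaining terms are bounded by $CE_\ell^2\le C\mathcal N^2\langle t\rangle^{-3m/2}$. Hence
$$\langle t\rangle^m\|\partial\varphi(t)\|\le C\bigl(\mathcal N(1)+\mathcal N^2\bigr).$$
Insert this and (4.8) into Lemma 4.4. Because $m/3>1$, we obtain $\mathcal N\le C(\mathcal N(1)+\mathcal N^{3/2})$. For small $\delta_1$ this gives $\mathcal N\le C\mathcal N(1)$, and (4.8) gives the decay. ∎

## Appendix A. Local solvability

We first solve a model problem on $\Omega'=I'\times\{|\eta|<\varepsilon\}$, where $I'$ is an interval. Let $\mathcal F^\mu(t,\xi,\eta,\partial\varphi)$ be smooth, vanish at $\partial\varphi=0$, and have a symmetric Jacobian $G$. Suppose that at $\partial\varphi=0$ this Jacobian has the block form of $g$, with $G^{00}>0>G^{11}$. With $\mathbf n$ the outer normal, consider
$$\partial_\mu\mathcal F^\mu=F,\qquad \mathbf n\cdot\mathcal F=\sigma\varphi_t-H\ \text{ on both ends},\qquad \mathbf n\cdot\mathcal F=0\ \text{ on the wall}.\tag{A.1}$$

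**Lemma A.1.** *There is $\tau_0>0$ with the following property. Let $(F,H)$ be smooth in $t\le\tau_0$ with values in $L^4(\Omega')\times W^{1,4}(\Omega')$, vanish for $t\le0$, and be small together with three time derivatives. Then (A.1) has a solution $\varphi\in C^\infty((-\infty,\tau_0];W^{2,4})$ that vanishes for $t\le0$ and has $\partial\varphi,\partial\varphi_t$ small in $W^{1,4}$. It is smooth away from the ends if $F$ is.*

*Each of these norms of $\varphi$ is bounded linearly by finitely many norms of the data, as long as those are at most one. For linear $\mathcal F$ no smallness is needed.*

*Proof.* Consider first the linear equation $\partial_\mu(G^{\mu\nu}\psi_\nu+R^\mu)=F'$, with the corresponding boundary conditions, end data $H'$ and zero past. Test with $\psi_t$, and integrate the terms $R\cdot\nabla\psi_t$ by parts in time. If $G$ is close to its value at zero and $\partial_tG$ is bounded, this gives
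$$\|\partial\psi(t)\|^2\le C\int_0^t\bigl(\|F'\|^2+\|H'\|^2_{L^2(\mathrm{ends})}+\|\partial_tR\|^2\bigr)dt'.\tag{A.2}$$
Apply (A.2) to the Galerkin approximations and their time derivatives. This produces a solution smooth in $t$ with values in $H^1$.

The spatial conormal problem has $W^{2,p}$ regularity for $p=2,4$. For the block form this follows by reflection across the ends, and for coefficients close to it in $W^{1,4}$ by a Neumann series. So $\psi$ is smooth in $t$ with values in $W^{2,4}$, provided $G,R,H'$ are smooth with values in $W^{1,4}$ and $F'$ with values in $L^4$.

We iterate on the time derivative of (A.1), starting from $\psi^0=0$. Given $\psi^j$, put $\varphi^j=\int_0^t\psi^j$. Let $\psi^{j+1}$ solve the linear problem with
$$G=G(\partial\varphi^j),\qquad R=(\partial_t\mathcal F)(\partial\varphi^j),\qquad (F',H')=(F_t,H_t).$$
Set $\|\psi\|_*=\sup_t(\|\partial\psi\|_{W^{1,4}}+\|\partial\psi_t\|_{H^1}+\|\partial\psi_{tt}\|)$. Use (A.2) for up to two time derivatives, and then the elliptic estimates. All terms coming from $R$ are time integrals of quantities controlled by $\|\psi^j\|_*$. We get
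$$\|\psi^{j+1}\|_*\le C\bigl(\text{data}+\tau_0^{1/2}\|\psi^j\|_*+\|\psi^j\|_*\|\psi^{j+1}\|_*\bigr),$$
so the iterates remain small if $\tau_0$ is small.

For any $N$, let $y_j=\sum_{i\le N}\|\partial\partial_t^i\psi^j\|^2$. By (A.2) and Moser's inequalities in $t$, applied at each point of $\Omega'$,
$$y_{j+1}(t)\le C_N\,\text{data}_N^2+C_N\int_0^t(y_j+y_{j+1})\,dt' .$$
Hence all time derivatives of $\psi^j$ are bounded uniformly in $j$, first in $H^1$ and then in $W^{2,4}$.

Finally, (A.2) gives $\|\partial(\psi^{j+1}-\psi^j)(t)\|^2\le C\int_0^t\|\partial(\psi^j-\psi^{j-1})\|^2dt'$, so the iteration converges. Integrating the limit equation in time gives (A.1). Smoothness away from the ends follows from Schauder estimates. ∎

*Proof of Lemma 4.1(i).* Cover $[\xi_1,\xi_2]$ by finitely many overlapping short intervals. On a slight enlargement of each, not extending past the inlet, choose a constant $v$ with $\partial_t+v\partial_\xi$ timelike. Take $v=0$ if the enlargement meets $\{\xi\le\xi_a\}$. In the coordinate $\xi-v(t-T)$ the equation has the form required in Lemma A.1, because the new $G^{11}$ is $k-2bv+av^2<0$.

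Subtract a constant from $\varphi$, and extend it across the exit by Seeley reflection in $\xi$. On each enlarged interval multiply it by a cutoff independent of $\eta$. The cutoff vanishes for $t\le T-3\tau$ and near the artificial ends, and equals $1$ for $t\ge T-2\tau$ on the original interval.

The product solves (A.1) up to time $T$, with data of size $C_\tau\sup E_6$ in the norms that must be small. These data vanish where the cutoff equals $1$ and $\xi\le\xi_2$. Switch them off between $T-\tau$ and $T$, and solve up to $T+\tau$ by Lemma A.1.

The difference of two solutions satisfies a linear equation with symmetric coefficients. Apply the energy identity with $\partial_t+v\partial_\xi$ on slabs that shrink faster than all characteristic speeds. The fluxes at the inlet and the exit have the good sign, so local uniqueness holds. For small $\tau$, the new solutions therefore agree with $\varphi$ for $t\le T$, and with each other on the overlaps. Together they give the extension. The linear case is identical. ∎

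*Proof of Lemma 4.1(ii).* We use the classical local theory for characteristic boundaries [13, 6, 14] in the following form. Consider a smooth solution with positive density of (1.2), with source terms and the slip condition, in a smooth bounded domain. Smooth compatible perturbations of the data and sources that are small in a fixed Sobolev norm produce a unique smooth solution for a uniform time. Each Sobolev norm of the difference is bounded linearly by a higher Sobolev norm of the perturbation, as long as the latter is small.

Close a slightly longer nozzle by smooth caps. As reference solution take $\bar U$, with its velocity cut off near the caps and a compensating source outside $\Omega$. The quoted result solves our problem for a short time. By finite propagation speed the solution equals $\bar U$ near $\Sigma$, so (1.4) holds.

We continue by the patching argument of (i), now with two pieces. On a slab at the inlet, upstream of both $I$ and $\xi_a$, the flow is potential and we use Lemma A.1. On the rest we cut off $U-\bar U$ and use the quoted result. The two solutions agree on the overlap by local uniqueness for (1.2). The slab at the inlet remains free of vorticity and entropy, because particles move downstream.

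Each step has a fixed length and loses finitely many derivatives, so finitely many steps reach $T_0$. Uniqueness follows from the two local uniqueness statements. ∎

## References

1. R. Courant, K. O. Friedrichs, *Supersonic Flow and Shock Waves*, Interscience, 1948.
2. M. Dafermos, G. Holzegel, I. Rodnianski, M. Taylor, Quasilinear wave equations on asymptotically flat spacetimes with applications to Kerr black holes, arXiv:2212.14093.
3. M. Dafermos, I. Rodnianski, Lectures on black holes and linear waves, arXiv:0811.0354.
4. S. Dyatlov, Spectral gaps for normally hyperbolic trapping, arXiv:1403.6401.
5. B. Fang, W. Xiang, F. Xiao, Local well-posedness of unsteady potential flows near a space corner of right angle, arXiv:2211.00936.
6. O. Guès, Problème mixte hyperbolique quasi-linéaire caractéristique, *Comm. Partial Differential Equations* 15 (1990).
7. P. Hintz, A. Vasy, Non-trapping estimates near normally hyperbolic trapping, arXiv:1311.7197.
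8. A. G. Kuz'min, Study of gas-flow stability in nozzles and diffusers, *USSR Comput. Math. Math. Phys.* 29:5 (1989), 66–75.
9. A. G. Kuz'min, Solvability of a boundary value problem for transonic flow in a nozzle, *Z. Anal. Anwend.* 19 (2000), 729–746.
10. T.-P. Liu, Nonlinear stability and instability of transonic flows through a nozzle, *Comm. Math. Phys.* 83 (1982).
11. M. Ohnawa, M. Suzuki, Asymptotic stability of transonic steady nozzle flows, arXiv:2610.33951.
12. J. Rauch, C. Xie, Z. Xin, Global stability of steady transonic Euler shocks in quasi-one-dimensional nozzles, arXiv:1107.5856.
13. S. Schochet, The compressible Euler equations in a bounded domain: existence of solutions and the incompressible limit, *Comm. Math. Phys.* 104 (1986).
14. P. Secchi, Well-posedness of characteristic symmetric hyperbolic systems, *Arch. Rational Mech. Anal.* 134 (1996).
15. W. G. Unruh, Experimental black-hole evaporation?, *Phys. Rev. Lett.* 46 (1981).
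16. C. Wang, Z. Xin, Smooth transonic flows in de Laval nozzles, arXiv:1304.2473.
17. S. Weng, Z. Xin, Smooth transonic flows with nonzero vorticity to a quasi two dimensional steady Euler flow model, arXiv:2309.07468.
18. H. Whitney, Differentiable even functions, *Duke Math. J.* 10 (1943).
19. J. Wunsch, M. Zworski, Resolvent estimates for normally hyperbolic trapped sets, arXiv:1003.4640.
20. H. Yuan, Y. He, Transonic potential flows in a convergent-divergent approximate nozzle, arXiv:0802.2324.
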